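\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Critical Exponents for Activated Random Walks\\ in Dimension Two and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

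\begin{document}
\maketitle

\begin{abstract}
We prove that, for Activated Random Walks on $\Z^d$, $d\ge2$, with Poisson initial condition and any finite sleep rate, the mean number of jumps per site at distance $\delta$ below the critical density is $\delta^{-(4-d)_+/d+o(1)}$. The exponent is thus $1$ in dimension two, $1/3$ in dimension three, and $0$ from dimension four on. The main step is a fluctuation bound for the stationary state, of central limit order when $d\le4$. It is derived from a new concentration inequality for functions that are monotone along a measure-preserving flow.
\end{abstract}

\section{Introduction}

In the Activated Random Walk model (ARW) on $\Z^d$, each particle is either active or asleep. An active particle performs a continuous-time simple random walk and, while no other particle shares its site, falls asleep at rate $\lambda\in(0,\infty)$. A sleeping particle stays put until another one steps onto its site and wakes it. We start from i.i.d.\ Poisson numbers of active particles with mean $\mu$. There is a critical density $\mu_c$ below which every site is visited finitely many times, and above which activity never stops~\cite{RS,RSZ}.

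Much of the literature is about locating this transition. Positivity of $\mu_c$ is due to Rolla and Sidoravicius~\cite{RS}, Sidoravicius and Teixeira~\cite{SiT}, and Stauffer and Taggi~\cite{StT}. Rolla and Tournier~\cite{RT} showed that activity persists if a positive density of particles leaves large boxes, and deduced that $\mu_c<1$ for biased walks. The symmetric case was completed by Asselah, Forien and Gaudilli\`ere~\cite{AFG}. In dimension one, Hoffman, Johnson and Junge~\cite{HJJ} proved the density conjecture, which says that a finite system with absorbing boundary drives itself to density $\mu_c$; see also Forien~\cite{F}.

The original interest of the model lies in its behavior near $\mu_c$~\cite{DRS,R}, about which little has been proved. Let $m(\mu)$ be the expected number of jumps ever made from the origin. In dimension one, with Bernoulli initial condition, Johnson and Richey~\cite{JR} showed that $m$ is finite below $\mu_c$ and conjectured that it diverges at $\mu_c$. Johnson, Junge and Meisel~\cite{JJM} ask for any power saving in the fluctuations of the one-dimensional stationary state. We know of no published determination of a critical exponent for symmetric ARW on $\Z^d$.

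Here we find the exponent of $m$ in every dimension $d\ge2$. From now on, $d\ge2$ and $\lambda$ are fixed.

\begin{theorem}\label{thm:main}
The mean $m(\mu)$ is finite for all $\mu<\mu_c$, and
\[
m(\mu_c-\delta)=\delta^{-(4-d)_+/d+o(1)}\qquad\text{as }\delta\downarrow0 .
\]
\end{theorem}

There is a companion statement at the critical point. Let $V_L=\{1,\dots,L\}^d$, and let $u_V(x)$ be the number of jumps made from $x$ when particles are removed upon leaving $V$. Put
\[
b_*=(2-d/2)_+ .
\]

\begin{theorem}\label{thm:window}
Uniformly over $|\mu-\mu_c|\le L^{-d/2}$, we have $L^{-d}\sum_{x\in V_L}\E\, u_{V_L}(x)=L^{b_*+o(1)}$.
\end{theorem}

These exponents have a simple explanation. The initial number of particles in a cube of side $L$ fluctuates by $L^{d/2}$. At density $\mu_c-\delta$, cubes of side up to $\delta^{-2/d}$ may therefore be overloaded, and removing their excess costs $L^{2-d/2}$ jumps per site. For the critical scaling of the divisible sandpile and of the parking model, where this mechanism is also at work, see Bou-Rabee and Panagiotis~\cite{BP1,BP2}. In those models the capacity of each site is prescribed. In ARW the capacity of a cube is produced by the dynamics, and $\mu_c$ is not explicit. The whole difficulty is to show that this capacity fluctuates no more than the initial condition does.

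To state this, let $\pi_V$ be the law of the configuration $\xi\in\{0,1\}^V$ left in a finite set $V$ when one starts with one active particle per site. By~\cite{LL}, this is the stationary state of the chain that repeatedly adds a particle and stabilizes $V$. Let $G_V$ be the Green function of the random walk killed on leaving $V$.

\begin{theorem}\label{thm:stat}
For all $\eps,A>0$, all large $L$ and every $V\subseteq V_L$,
\[
\pi_V\Big(\max_{x\in V}\Big|\sum_{y\in V}G_V(x,y)\big(\xi(y)-\mu_c\big)\Big|>L^{b_*+\eps}\Big)\le e^{-(\log L)^A}.
\]
\end{theorem}

Take $V=V_L$ and $\varphi\in C_c^2((0,1)^d)$. Summation by parts gives
\[
\Big|\sum_x\varphi(x/L)\big(\xi(x)-\mu_c\big)\Big|\le C_\varphi L^{d-2+b_*+\eps},
\]
which is $C_\varphi L^{d/2+\eps}$ for $d=2,3,4$. This is the order of the central limit theorem, and the centering is by $\mu_c$ itself. In particular, the density conjecture follows for all $d\ge2$.

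The usual concentration inequalities do not give such a bound, because changing a single instruction may set off a system-wide avalanche. We use instead that a local change can be compensated by adding a few particles, and that adding particles preserves $\pi_V$. The abstract form of this argument is as follows.

Let $X=(X_j)_j$ be a finite family of independent variables with values in standard Borel spaces. Let $(\tau_\bs)$, where $\bs=(s_j)_j$ is a real vector, be a measurable additive group of transformations. Assume that each $\tau_\bs$ acts on every coordinate $X_j$ separately and preserves its law. Fix numbers $a_j\ge0$ and $\gamma_j>0$. We say that $\bs$ \emph{covers} a pair $(X,X')$ if $\bs\ge0$ and $s_j\ge a_j$ whenever $X_j\ne X'_j$.

\begin{proposition}\label{pro:level}
Let $T$ be a bounded measurable function such that
\begin{equation}\label{eq:flow}
T(\tau_\bs X')\le T(X)+\bg\cdot\bs
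\end{equation}
whenever $\bs$ covers $(X,X')$. Then $\PP(|T-\E T|\ge z)\le2\exp\big(-2z^2/\sum_ja_j^2\gamma_j^2\big)$ for all $z>0$.
\end{proposition}

For the trivial action this is McDiarmid's inequality~\cite{McD}. In general $T$ need not have bounded differences, since~\eqref{eq:flow} allows it to drop by any amount along the flow.

Several ideas in the proof come from elsewhere. Monotonicity and invariance under added forces are the standard ingredients of the physics of pinned interfaces~\cite{NF}, where $2-d/2$ is known as Larkin's exponent. Letting extra particles walk out first is a device from~\cite{LL,F}, and a union bound over boundary inputs is used in dimension one in~\cite{JJM}. Comparison with local solutions and regularity across scales follow the pattern of stochastic homogenization~\cite{AS}. Passing from concentration to control of the mean is in the spirit of~\cite{Al}, and the change of density in our lower bounds is that of~\cite{CCFS}.

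Section~\ref{sec:notation} sets up the site-wise representation, and Section~\ref{sec:linear} shows how bounds on $\pi_V$ control odometers. In Section~\ref{sec:exponents} we deduce the three theorems from one estimate on $\pi_V$. That estimate is proved in Sections~\ref{sec:conc} and~\ref{sec:mean}, after Proposition~\ref{pro:level} has been established in Section~\ref{sec:level}. Section~\ref{sec:comments} discusses what remains open.

\section{Notation and site-wise representation}\label{sec:notation}

A cube of side $s$ is a translate of $V_s$, and $3Q$ is the cube concentric with $Q$ of three times its side. The Euclidean norm is $|x|$, while $\dist$ and $\|\cdot\|$ refer to supremum norms. Constants $c,C$ may change from line to line.

Let $P$ be the transition operator of simple random walk. For finite $W$, let $\partial W$ be its outer boundary. Set $G_Wf=\sum_yG_W(\cdot,y)f(y)$, which vanishes off $W$, and $g_W=G_W\I$. Let $H_Wf$ be the function that is harmonic in $W$ and equals $f$ off $W$, so that $f=H_Wf+G_W(f-Pf)$. We use standard random walk estimates freely~\cite{LaL}. In particular, if $W$ lies in a cube of side $s\le L$, then
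\begin{equation}\label{eq:green}
g_W\le Cs^2,\quad G_W(x,y)\le \frac{C\log L}{(1+|x-y|)^{d-2}},\quad \sum_yG_W(x,y)^2\le Cs^{2b_*}(\log L)^3 .
\end{equation}

An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $A$, it fails with probability at most $e^{-(\log L)^A}$ once $L$ is large. We write $Z\prec Z'$ if $Z\le L^\eps Z'$ w.o.p.\ for every $\eps>0$, and $O_\prec(Z')$ for a quantity whose absolute value is $\prec Z'$. These statements are uniform in the sets, sites and data involved. A collection has \emph{few} elements if it has at most $e^{(\log L)^C}$, so that few events holding w.o.p.\ also hold simultaneously w.o.p. By~\eqref{eq:green} and Bernstein's inequality, an i.i.d.\ Bernoulli or Poisson field $\eta$ with bounded mean $t$ satisfies
\begin{equation}\label{eq:iid}
\|G_W(\eta-t)\|\prec s^{b_*}.
\end{equation}

\subsection{Supersolutions}

Each site $x$ carries a stack $\omega_x$. It consists of \emph{instructions} $(I^{x,k})_{k\ge1}$, which are uniform neighbors of $x$, and \emph{marks} $(\sigma^{x,k})_{k\ge0}$, which are Bernoulli with parameter $\lambda/(1+\lambda)$. All are independent. The mark $\sigma^{x,k}$ records whether the usual stack of~\cite{RS} contains a sleep instruction between its $k$-th and $(k+1)$-th jumps. For $u:\Z^d\to\N_0$, let
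\[
\inn(u)(y)=\sum_x\#\{k\le u(x):I^{x,k}=y\}.
\]
Given a configuration $\eta$ of active particles, we call $u$ a \emph{supersolution in $W$} if
\begin{equation}\label{eq:super}
\eta(x)+\inn(u)(x)-u(x)\le\sigma^{x,u(x)}\qquad\text{for all }x\in W .
\end{equation}

We recall the abelian property in the following form~\cite{RS,R}. For finite $W$ and boundary data $\beta$, there is a least supersolution $u_W^\beta$ in $W$ that equals $\beta$ off $W$. It is obtained by making a particle jump from any site of $W$ where~\eqref{eq:super} fails, until there is none. The left side of~\eqref{eq:super} is then the final configuration, with values in $\{0,1\}$.

The function $u_W^\beta$ increases with $\eta$ and $\beta$, and lies below every supersolution in $W$ that is at least $\beta$ off $W$. If $u=u_W^\beta$ and $W'\subseteq W$, then $u=u_{W'}^u$. We have $u_V=u_V^0$. The increasing limit $u_{\Z^d}$ of $u_V$ has the law of the number of jumps in the infinite system. It is a.s.\ finite for $\mu<\mu_c$ and a.s.\ infinite for $\mu>\mu_c$.

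We also use the theorem of Levine and Liang~\cite{LL} that $\pi_W$ is preserved by adding a particle at any site and stabilizing. It implies that \emph{every deterministic configuration $\eta\ge1$ on $W$ stabilizes to $\pi_W$}.

\begin{lemma}[Gluing]\label{lem:glue}
Let $V$ be finite or equal to $\Z^d$, and let $\bar u:\Z^d\to\N_0$. For each $i$, let $w_i$ be a supersolution in $W_i$ with $w_i\ge\bar u$ on $\partial W_i$. Suppose that, at each $x\in V$, either $\bar u$ satisfies~\eqref{eq:super}, or $w_i(x)\le\bar u(x)$ for some $i$ with $x\in W_i$. Then $u_V\le\bar u$.
\end{lemma}

\begin{proof}
Let $u(x)$ be the minimum of $\bar u(x)$ and of the $w_i(x)$ with $x\in W_i$. For each $x\in V$, one of these functions satisfies~\eqref{eq:super} at $x$, equals $u$ at $x$, and is at least $u$ at the neighbors of $x$. Since $\inn$ is increasing, $u$ is a supersolution in $V$.
\end{proof}

\subsection{Fluctuations of the jumps}

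A \emph{stopping odometer} counts the instructions read at each site by a procedure that reads finitely many of them, one at a time and in the order of each stack. Each choice may depend on the instructions already read, on the marks, and on independent randomness.

Write $\theta^v\omega$ for the stacks with the first $v(x)$ instructions and marks deleted at each $x$. If the procedure producing $v$ ignores the marks, then $\theta^v\omega$ has the law of $\omega$ and is independent of the history of the procedure. We write $\inn^Y$ for $\inn$ computed with stacks $Y$, and set $\nu(u)=\inn(u)-Pu$.

\begin{lemma}\label{lem:noise}
Let $W$ lie in a cube of side $L$, and let $u,v$ be stopping odometers that are w.o.p.\ at most $L^C$. Then
\[
\|G_W(\nu(u)-\nu(v))\|\prec1+\max_{W\cup\partial W}|u-v|^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $x\in W$ and let $\phi=G_W(x,\cdot)$. Run the procedure for $v$ and then the one for $u$. The instructions read for the first time in the second run are those between $v$ and $u\vee v$. Such an instruction at $z$, pointing to $y$, contributes $\phi(y)-P\phi(z)$ to $G_W(\nu(u\vee v)-\nu(v))(x)$.

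These contributions are martingale differences bounded by $b_z=2\max_{y\sim z}|\phi(y)-\phi(z)|$. The sum $\sum_zb_z^2$ is at most a constant times the Dirichlet energy of $\phi$, hence at most $CG_W(x,x)\le C\log L$. The exponential martingale inequality shows that, with probability at least $1-2e^{-ct^2/(h\log L)}$, either the total contribution is at most $t$ in absolute value or $\max_{W\cup\partial W}|u-v|>h$. Take a union bound over $x$ and dyadic $h\le L^C$, and repeat with $u$ and $v$ exchanged.
\end{proof}

In our applications the bound $L^C$ holds because an odometer is at most the one obtained by letting all particles walk out of the domain.

\section{Linear approximation of the odometer}\label{sec:linear}

We first show that information on $\pi_W$ determines the odometer of any initial condition, up to small errors. The lemmas of this section are stated for deterministic $\eta\le L^C$. We apply them to random $\eta$, independent of the stacks, by conditioning.

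\begin{lemma}\label{lem:predict}
Let $W$ lie in a cube of side $L$. Suppose that $\|G_W\xi-\psi\|\prec R$ for $\xi\sim\pi_W$, where $\psi$ is deterministic and $1\le R\le L^C$. Define the \emph{prediction}
\[
p=H_W\beta+G_W\eta-\psi ,
\]
and let $h\in[1,L^C]$ bound $|p|$ on $W$ and $\beta$ on $\partial W$. Then, on $W$,
\[
p-u_W^\beta\prec R+\sqrt h\qquad\text{and}\qquad u_W^\beta-p\prec R+\sqrt h+\max_Wp_- .
\]
If moreover $p\ge L^\eps(R+\sqrt h)$ on $W$ for some fixed $\eps>0$, then $u_W^\beta$ can be coupled with $\xi\sim\pi_W$ so that $\|u_W^\beta-H_W\beta-G_W(\eta-\xi)\|\prec\sqrt h$.
\end{lemma}

\begin{proof}
Let one extra particle from each site of $W$ walk out of $W$, using the stacks $\omega$. Their odometer $v$ satisfies $v=1+\inn(v)$ on $W$. We realize $u=u_W^\beta$ with the stacks $Y=\theta^v\omega$. Let $u^+$ be the least supersolution for $\eta+1$ and $\omega$, with the same data $\beta$. Its final configuration $\xi$ has law $\pi_W$. Put $\hat u=u^+-v$.

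The function $v+u$ is a supersolution for $\eta+1$ and $\omega$, so $u\ge\hat u$. If $\hat u\ge0$, then $\hat u$ is a supersolution for $\eta$ and $Y$, and so $u=\hat u$.

Subtracting the equations for $u^+$ and $v$ gives
\[
\hat u=H_W\beta+G_W(\eta-\xi)+G_W(\nu(u^+)-\nu(v)).
\]
By Lemma~\ref{lem:noise}, the maximum $Z$ of $|\hat u|$ on $W\cup\partial W$ satisfies $Z\prec h+R+\sqrt Z$. Hence $Z\prec h+R$, and the last term in the display is $O_\prec(\sqrt{h+R})$. This proves the lower bound on $u$. Under the additional assumption, $\hat u\ge0$ w.o.p.\ and $R\le h$, which proves the last claim.

For the upper bound, raise $\beta$ by the constant $\lceil\max p_-+L^\eps(R+\sqrt h)\rceil$. This raises $p$ by the same constant and can only increase $u$. For the new data the error $\hat u-p$ is $O_\prec(L^{\eps/2}(R+\sqrt h))$, so $u=\hat u$ w.o.p. Since $\eps$ is arbitrary, the bound follows.
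\end{proof}

For $b\in[b_*,2]$, consider the following statement.

\begin{quote}
$\cH(b)$: there is $\zeta\in[0,1]$ such that $\|G_V(\xi-\zeta)\|\prec L^b$ for $V\subseteq V_L$ and $\xi\sim\pi_V$.
\end{quote}

It is trivial for $b=2$. It implies $\|G_W(\xi-\zeta)\|\prec s^b$ for $\xi\sim\pi_W$ whenever $W$ lies in a cube of side $s\le L$. Indeed, we may apply it at scale $s$ if $s\ge L^\eps$, and use $g_W\le Cs^2$ otherwise.

In the rest of this section we assume $\cH(b)$, and fix $V\subseteq V_L$ and $h\in[L^b,L^C]$. We assume that $\eta$ is \emph{tame}, meaning that for every cube $Q$ of side $s\le L$,
\[
-G_{Q\cap V}(\eta-\zeta)\prec s^b\qquad\text{and}\qquad G_{Q\cap V}(\eta-\zeta)\prec h .
\]
We measure the distance from the prediction by
\[
D_W(u)=\max_W|u-H_Wu-G_W(\eta-\zeta)| .
\]
For $W=Q\cap V$ and deterministic $\beta\le h$, Lemma~\ref{lem:predict} gives $D_W(u_W^\beta)\prec s^b+\sqrt h$. We need the same bound for data that depend on the stacks.

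\begin{lemma}\label{lem:net}
Let $W=Q\cap V$ as above, and let $\cN$ be a deterministic set of few functions on $\partial W$. For every $\eps>0$, w.o.p.\ all $\beta\le h$ satisfy
\[
D_W(u_W^\beta)\le2\dist(\beta,\cN)+L^\eps(s^b+\sqrt h).
\]
\end{lemma}

\begin{proof}
Let $\beta_0\in\cN$ be closest to $\beta$, and let $k=\lceil\|\beta-\beta_0\|\rceil$. Then $\beta$ lies between $0\vee\lceil\beta_0-k\rceil$ and $\lfloor h\wedge(\beta_0+k)\rfloor$, and is within $2k$ of both. We may assume $k\le L^C$, so there are few such functions. Apply the deterministic case to all of them and use monotonicity in $\beta$.
\end{proof}

\begin{lemma}\label{lem:entropy}
For each cube $q$ of side $s\le L$ there is a set of few functions on $q$ with the following property. Every $f$ that is bounded by $L^C$, vanishes off $V$ and is harmonic in $3q\cap V$ is within distance $1$ of this set on $q$.
\end{lemma}

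\begin{proof}
This is clear if $s\le(\log L)^3$. Otherwise, let $S$ be the transition matrix of the lazy walk killed outside $3q\cap V$. Let $t=\lfloor s^2/(\log L)^2\rfloor$ and $t'=\lfloor t/(\log L)^2\rfloor$. By optional stopping, $|f-S^tf|\le L^Ce^{-c(\log L)^2}$ on $q\cap V$.

The matrix $S$ is symmetric with spectrum in $[0,1]$. The number of its eigenvalues $\alpha$ with $\alpha^{t'}\ge1/e$ is at most $e\operatorname{tr}S^{t'}\le Cs^d(t')^{-d/2}\le C(\log L)^{2d}$. The other eigenvalues satisfy $\alpha^t\le e^{-(\log L)^2}$. Thus $f$ is within $1/2$ on $q$ of a fixed space of dimension at most $C(\log L)^{2d}$, and it suffices to discretize a ball of radius $L^C$ in this space.
\end{proof}

\begin{lemma}\label{lem:regular}
For every cube $Q$ of side $s\le L$, we have $D_{Q\cap V}(u_V)\prec s^b+\sqrt h$.
\end{lemma}

\begin{proof}
Let $u=u_V$, with final configuration $\xi$. Lemma~\ref{lem:predict} gives $\|u\|\prec h$. Let $e(s)$ be the maximum of $D_{Q\cap V}(u)$ over cubes of side at most $s$. Since
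\[
u-H_Wu-G_W(\eta-\zeta)=G_W(\zeta-\xi)+G_W\nu(u)\qquad\text{for }W\subseteq V,
\]
Lemma~\ref{lem:noise} gives $e(s)\prec\sqrt h$ for $s\le(\log L)^2$.

For larger $s$, cover $\partial(Q\cap V)$ by $(\log L)^C$ cubes $q$ of side at most $s/(3\log L)$. On each of them, $u$ is within $e(s/\log L)$ of $G_{3q\cap V}(\eta-\zeta)+H_{3q\cap V}u$. The first term is deterministic, and Lemma~\ref{lem:entropy} applies to the second. So the boundary values of $u$ are within $e(s/\log L)+1$ of a deterministic set of few functions. By Lemma~\ref{lem:net}, w.o.p.\ for all these $s$,
\[
e(s)\le2e(s/\log L)+L^\eps(s^b+\sqrt h).
\]
We iterate at most $\log L/\log\log L$ times, which costs a factor $L^{o(1)}$.
\end{proof}

\section{Critical exponents}\label{sec:exponents}

In this section we prove Theorems~\ref{thm:main}, \ref{thm:window} and~\ref{thm:stat}, assuming the following result.

\begin{proposition}\label{pro:H}
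The statement $\cH(b_*)$ holds.
\end{proposition}

Let $\zeta$ be the corresponding constant. We apply Lemma~\ref{lem:predict} with $\psi=\zeta g_W$ throughout.

\begin{proof}[Proof of Theorem~\ref{thm:stat} and of the upper bound in Theorem~\ref{thm:main}]
If $\mu>\zeta$, then Lemma~\ref{lem:predict} and~\eqref{eq:iid} show that $u_{V_L}\ge c(\mu-\zeta)L^2$ at the center of $V_L$, w.o.p. Hence $\mu_c\le\zeta$.

Now let $\mu=\zeta-\delta$ with $\delta\in(0,\zeta]$. Fix a small $\eps>0$, and let $L$ satisfy $\delta L^2\ge L^{b_*+\eps}$. Define
\[
\phi(y)=\tfrac\delta2(L^2+|y|^2),
\]
so that $P\phi-\phi=\delta/2$. For $x\in\Z^d$, put $L_x=L+|x|$ and note that $\delta L_x^2\ge L_x^{b_*+\eps}$. Let $Q_x$ be a cube centered at $x$ whose side is a small constant times $L_x$, and let $w_x=u_{Q_x}^{\lceil\phi\rceil}$.

We use $L_x$ as the large parameter. The prediction for $w_x$ is
\[
\phi-\tfrac\delta2g_{Q_x}+O_\prec(L_x^{b_*}).
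\]
If the constant is small enough, this is positive and of order $\delta L_x^2$ throughout $Q_x$. At $x$ it lies below $\phi(x)$ by at least $c\delta L_x^2$. The error in Lemma~\ref{lem:predict} is
\[
O_\prec\big(L_x^{b_*}+(\delta L_x^2)^{1/2}\big)=O_\prec\big(L_x^{-\eps/2}\delta L_x^2\big).
\]
So, for $L\ge L_0(\eps)$, we have $w_x(x)\le\phi(x)$ except with probability $e^{-(\log L_x)^2}$.

Summing over $x$ and using Lemma~\ref{lem:glue} with $\bar u=\lceil\phi\rceil$, we obtain
\[
\PP\big(u_{\Z^d}(0)>\delta L^2\big)\le L^{-10}\qquad\text{for all }L\ge L_\delta=\max\big(L_0,\delta^{-1/(2-b_*-\eps)}\big).
\]
Therefore $m(\mu)\le C\delta L_\delta^2<\infty$, and $\mu_c=\zeta$. This proves Theorem~\ref{thm:stat}. Letting $\eps\to0$ gives the upper bound in Theorem~\ref{thm:main}, because $b_*/(2-b_*)=(4-d)_+/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window} and of the lower bound in Theorem~\ref{thm:main}]
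Write $b=b_*$ and $V=V_L$, and let $|\mu-\mu_c|\le L^{-d/2}$. By~\eqref{eq:iid}, we have $\|G_{Q\cap V}(\eta-\mu_c)\|\prec s^b$ for cubes $Q$ of side $s\le L$. So $\eta$ is tame with $h=L^b$, and $\|u_V\|\prec L^b$. As $\E\, u_V(x)^2\le L^C$, the upper bound in Theorem~\ref{thm:window} follows.

For $d\ge4$ both lower bounds are immediate, since $\E\, u_V(x)\ge\PP(\eta(x)\ge2)\ge c$. Let $d\in\{2,3\}$, so that $b=2-d/2>0$. Suppose that, for some $\alpha\in(0,b)$ and along a sequence of pairs $(L,\mu)$,
\[
\sum_{x\in V}\E\, u_V(x)\le L^{d+b-\alpha}.
\]
We will show that a slightly supercritical system then has too small an odometer.

\textbf{Step 1: from the mean to the maximum.}
Let $s=L^{1-\alpha/(4d)}$ and $x\in V$. Apply Lemma~\ref{lem:regular} to the cubes centered at $x$ with side between $s/2$ and $s$. Their boundaries are disjoint, and their exit distributions from $x$ are bounded by $Cs^{1-d}$. Averaging over these cubes gives
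\[
u_V(x)\le Cs^{-d}\sum_{y\in V}u_V(y)+O_\prec(s^b+L^{b/2}).
\]
Put $\alpha'=b\alpha/(8d)$. By Markov's inequality, $\|u_V\|\le L^{b-\alpha'}$ except with probability $2L^{-\alpha/2}$.

\textbf{Step 2: changing the density.}
Change each Poisson mean in $V$ by at most $3L^{-d/2}$. As $\mu_c>0$, the new law has a density with bounded second moment with respect to the old one. By the Cauchy--Schwarz inequality, $\|u_V\|\le L^{b-\alpha'}$ still holds except with probability $CL^{-\alpha/4}$.

\textbf{Step 3: a local supersolution.}
From now on, let $\eta$ have mean $\mu_c+L^{-d/2}$. Let each site of $\partial V$ emit a Poisson number of particles with mean $L^b$. These particles walk along the stacks and are discarded when they land outside $V$. At each arrival in $V$, a particle is dropped there with probability $L^{-2}$. Let $v$ be their odometer.

We have $\E v=L^b$ on $\partial V$ and $\E v=(1-L^{-2})P\E v$ on $V$. Hence, for some constant $c_1>0$, we have $\E v\le(1-2c_1)L^b$ on the middle cube of side $\lfloor L/3\rfloor$. The number of visits of one particle to a given site has a geometric tail on the scale $\log L$, so Bernstein's inequality gives $\|v-\E v\|\prec L^{b/2}$.

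The dropped particles form independent Poisson variables with means at most $L^{b-2}=L^{-d/2}$. Add them to $\eta$ and stabilize $V$ with the stacks $\theta^v\omega$, obtaining an odometer $u'$ to which Step~2 applies. Then $v+u'$ is a supersolution for $\eta$ in $V$. With $k=\lfloor(1-c_1)L^b\rfloor$, it is at least $k$ on $\partial V$ and at most $k$ on the middle cube, except with probability $CL^{-\alpha/4}$.

\textbf{Step 4: gluing.}
Let $L'=\lfloor L^{1+\alpha/(8d)}\rfloor$, and cover $V_{L'}$ by $CL^{\alpha/8}$ translates of the middle cube. By Step~3 and Lemma~\ref{lem:glue} with $\bar u\equiv k$, we have $u_{V_{L'}}\le L^b$ with probability tending to one.

On the other hand, the prediction at the center of $V_{L'}$ is of order $L^{-d/2}(L')^2=L^b(L'/L)^2$. The error in Lemma~\ref{lem:predict} is $O_\prec((L')^b+L^{b/2}L'/L)$, which is smaller by a power of $L$. This is a contradiction, and Theorem~\ref{thm:window} is proved.

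Finally, take $L=\lfloor\delta^{-2/d}\rfloor$. Since $u_{\Z^d}\ge u_V$, we get $m(\mu_c-\delta)\ge L^{b-o(1)}=\delta^{-(4-d)/d+o(1)}$.
\end{proof}

\section{A concentration inequality}\label{sec:level}

In this section we prove Proposition~\ref{pro:level}, and a variant that allows for an exceptional event. We view $T$ as the height of a monotone set and average out the variables one at a time. Before averaging out $X_j$, we switch to measuring heights in the $j$-th direction, in which the influence of $X_j$ is bounded. The key point is that switching does not change the law of the height.

\begin{proof}[Proof of Proposition~\ref{pro:level}]
Let $|T|\le B$. Call a set $A$ of pairs $(\bs,X)$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(i)] If $(\bs,X)\in A$ and $\bs-\bs'$ covers $(X,X')$, then $(\bs',X')\in A$.
\item[(ii)] If $\bg\cdot\bt=0$, then $(\bs+\bt,X)\in A$ if and only if $(\bs,\tau_\bt X)\in A$.
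\item[(iii)] The set $A$ contains $\{\bg\cdot\bs<-B\}$ and is contained in $\{\bg\cdot\bs\le B\}$.
\end{enumerate}
The set $A_0=\{\bg\cdot\bs\le T(\tau_\bs X)\}$ is admissible. Properties (ii) and (iii) are clear. For (i), the pair $(\tau_{\bs'}X',\tau_{\bs'}X)$ differs in the same coordinates as $(X,X')$, so~\eqref{eq:flow} gives $T(\tau_\bs X)\le T(\tau_{\bs'}X')+\bg\cdot(\bs-\bs')$.

\textbf{Switching direction.}
For admissible $A$, let $\be_j$ be the $j$-th basis vector and define
\[
\Theta_j(\bs,X)=\sup\{\bg\cdot\bs':\bs'\in\bs+\R\be_j,\ (\bs',X)\in A\}.
\]
If $\bs'$ is the point of this line with $\bg\cdot\bs'=z$, then (i) gives
\[
\{\Theta_j>z\}\subseteq\{(\bs',X)\in A\}\subseteq\{\Theta_j\ge z\}.
\]
By (ii), the probability of the middle event depends only on $z$. So the law of $\Theta_j(\bs,X)$ depends neither on $j$ nor on $\bs$. We call it the law of $A$. The law of $A_0$ is that of $T$.

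\textbf{Averaging one variable.}
Let $\bar\Theta$ be obtained from $\Theta_j$ by integrating out $X_j$, and let $A'=\{\bg\cdot\bs\le\bar\Theta(\bs,X)\}$. We check that $A'$ is admissible.

Property (iii) is clear. For $\bg\cdot\bt=0$ we have $\Theta_j(\bs+\bt,X)=\Theta_j(\bs,\tau_\bt X)$. This identity survives the integration, because $\tau_\bt$ acts on each coordinate separately and preserves its law. So (ii) holds. Next, suppose that $\bs-\bs'$ covers $(X,X')$. It still does if we replace both $X_j$ and $X'_j$ by a common value. For the modified pair, property (i) for $A$ gives
\[
\Theta_j(\bs',X')-\bg\cdot\bs'\ge\Theta_j(\bs,X)-\bg\cdot\bs .
\]
Integrating over the common value proves (i) for $A'$.

The function $\bar\Theta$ is constant along lines in direction $\be_j$, so the law of $A'$ is that of $\bar\Theta$. By (i), changing $X_j$ alone changes $\Theta_j$ by at most $a_j\gamma_j$. Hence $\E\Theta_j=\E\bar\Theta$ and, by Hoeffding's lemma,
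\[
\E e^{z\Theta_j}\le e^{z^2a_j^2\gamma_j^2/8}\,\E e^{z\bar\Theta}\qquad\text{for all }z\in\R .
\]

\textbf{Conclusion.}
The set $A'$ does not depend on $X_j$, nor on any variable on which $A$ did not depend. After averaging all the variables in turn we reach a deterministic set. Its law is a point mass, necessarily at $\E T$. Thus $\E e^{z(T-\E T)}\le\exp(z^2\sum_ja_j^2\gamma_j^2/8)$, and the claim follows.
\end{proof}

The proof remains valid when $T$ is only upper semianalytic, since this class is stable under the suprema and integrals that we used~\cite[Chapter~7]{BS}. This settles measurability in the next lemma.

\begin{lemma}\label{lem:robust}
Let $T$ be a bounded Borel function on a Borel set $\cG$, and let $\bt\ge0$. Suppose that~\eqref{eq:flow} holds whenever $X\in\cG$, $\tau_\bs X'\in\cG$ and $\bs-\bt$ covers $(X,X')$. Then there is $z_0\in\R$ such that, for all $z>0$,
\[
\PP\big(\cG,\ |T-z_0|>z+\bg\cdot\bt\big)\le2\exp\Big(-2z^2\Big/\sum_ja_j^2\gamma_j^2\Big).
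\]
\end{lemma}

\begin{proof}
With $|T|\le B$, define on the whole space
\[
T^\sharp(X)=(-B)\vee\sup\{T(\tau_\bs X')-\bg\cdot\bs:\ \bs\text{ covers }(X,X'),\ \tau_\bs X'\in\cG\}.
\]
Suppose that $\bs'$ covers $(X,X'')$ and that $\bs$ covers $(\tau_{\bs'}X'',X')$. Then $\bs+\bs'$ covers $(X,\tau_{-\bs'}X')$, and $\tau_{\bs+\bs'}$ maps $\tau_{-\bs'}X'$ to $\tau_\bs X'$. It follows that $T^\sharp$ satisfies~\eqref{eq:flow} everywhere. Taking $X''=X$ and $\bs'=\bt$ and using the hypothesis, we also get
\[
T^\sharp(\tau_\bt X)-\bg\cdot\bt\le T(X)\le T^\sharp(X)\qquad\text{for }X\in\cG .
\]
Apply Proposition~\ref{pro:level} to $T^\sharp$, and recall that $\tau_\bt X$ has the law of $X$.
\end{proof}

\section{Concentration of the stationary state}\label{sec:conc}

We prove Proposition~\ref{pro:H} by improving the exponent in $\cH(b)$ step by step. For $b\in(b_*,2]$, put
\[
\kappa=\frac{b}{4(d+5)},\qquad b'=b-\kappa(b-b_*).
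\]
Let $\psi_V$ be the mean of $G_V\xi$ under $\pi_V$.

\begin{proposition}\label{pro:conc}
If $\cH(b)$ holds, then $\|G_V\xi-\psi_V\|\prec L^{b'}$ for $V\subseteq V_L$ and $\xi\sim\pi_V$.
\end{proposition}

We apply Lemma~\ref{lem:robust} with one variable for each block of side about $L^{1-\kappa}$, and with a flow that adds particles. Letting added particles walk out shifts each stack by an amount that depends on distant stacks, so it does not act on the blocks separately. We therefore first represent the stacks in a way that turns this shift into a translation of independent variables.

\subsection{The variables and the flow}

Fix $V\subseteq V_L$, a site $x_0\in V$ and $\eps>0$. Set
\begin{gather*}
K=L^\kappa,\qquad r=\lfloor L/K\rfloor,\qquad \ell=\lfloor(r^2/K)^{1/d}\rfloor,\qquad M=\lceil e^{K^{1/4}}\rceil,\\
h=2d\lceil L^{1.01b}\rceil,\qquad h_1=K^dL^{1.02b},\qquad N=K^dL^{0.51b}.
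\end{gather*}
Since $K^{d+5}=L^{b/4}$, we have for large $L$
\begin{equation}\label{eq:scales}
\sqrt{h_1}\le N\qquad\text{and}\qquad NK^3(\log L)^2\le r^b .
\end{equation}

Choose a deterministic $\eta':V\to\{0,1\}$ such that $\|G_{Q\cap V}(\eta'-\zeta)\|\prec s^{b_*}$ for all cubes $Q$ of side $s\le L$. A typical Bernoulli sample will do. Throughout this section the initial condition is
\[
\eta=\eta'+h\,P\I_{V^c}\qquad\text{on }V.
\]
Since $G_VP\I_{V^c}=1$ on $V$, this configuration is tame, and its prediction in $V$ is $h+O_\prec(L^{b_*})$.

Let $\Lambda=\ell\Z^d$. Given $k:V\to\N_0$, start $k(x)$ particles at each $x\in V$. Let each of them make one jump, and then keep walking along the stacks until it lands in $\Lambda$ or outside $V$. Their odometer $F(k)$ vanishes off $V$ and is the least solution of
\begin{equation}\label{eq:relay}
F=k+\I_{V\setminus\Lambda}\inn(F)\qquad\text{on }V .
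\end{equation}

Let $(U_x)_{x\in V}$ be independent and uniform on $\R/M\Z$, which we identify with $[0,M)$. Tile $\Z^d$ by cubes of side $r$, and let $B_1,\dots,B_n$ be those that meet $V$, so that $n\le CK^d$. Our variables are
\[
X_j=(\omega_x,U_x)_{x\in B_j\cap V}\qquad(1\le j\le n),
\]
together with a constant variable $X_0$. Define
\[
F(X)=F(\lfloor U\rfloor),\qquad Y(X)=\theta^{F(X)}\omega ,
\]
and let $u(X)$ be the odometer $u_V$ of $\eta$ computed with the stacks $Y(X)$. These stacks have the law of $\omega$ and are independent of $U$.

Let $Q_j$ be the cube of side $7r$ concentric with $B_j$, and let $W_j=Q_j\cap V$. For $\bs=(s_0,\dots,s_n)$, define
\[
f_\bs=\sum_{j=0}^ns_jf_j,\qquad f_0=\I_{\Lambda\cap V},\qquad f_j=(r^{-2}+P\I_{V^c})\I_{W_j}\quad(j\ge1).
\]
The map $\tau_\bs$ leaves $\omega$ unchanged and adds $\phi_\bs(x)$ to $U_x$ modulo $M$, where
\[
\phi_\bs=f_\bs\ \text{ on }V\setminus\Lambda,\qquad\phi_\bs=G_Vf_\bs\ \text{ on }V\cap\Lambda .
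\]
This is a group of transformations acting on each $X_j$ separately and preserving its law.

The function $G_V(\I_{W_j}P\I_{V^c})$ is the probability that the walk leaves $V$ from a site of $W_j$, so it is at most the probability of hitting $Q_j$. Together with~\eqref{eq:green}, this shows that for a large constant $C$ the weights
\[
\gamma_0=CK^3\log L,\qquad\gamma_j=C\big(1+\dist(x_0,B_j)/r\big)^{2-d}\log L\quad(j\ge1)
\]
satisfy
\begin{equation}\label{eq:weights}
\|G_Vf_0\|+1\le\gamma_0,\qquad G_Vf_j(x_0)\le\gamma_j,\qquad\sum_{j\ge1}\gamma_j^2\prec K^{2b_*}.
\end{equation}

Let $\cS=\{\bs\ge0:\bg\cdot\bs\le2h\}$. For $\bs\in\cS$ and $j\ge1$ we have $s_j\le ChK^{d-2}$. Also, $\|G_V\sum_{j\ge1}f_j\|\le CK^2$. Hence
\begin{equation}\label{eq:range}
0\le\phi_\bs\le G_Vf_\bs\le ChK^d\le h_1/3\qquad\text{for }\bs\in\cS .
\end{equation}

Finally, we prepare a set of boundary data for each $W_j$. Let $q_j$ be the concentric cube of side $9r$, and let $W'_j=3q_j\cap V$. Consider the functions
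\begin{equation}\label{eq:class}
G_{W'_j}(\eta-\zeta+f_\bs)+f,
\end{equation}
where $\bs\in\cS$ and $f$ is bounded by $h_1$, vanishes off $V$ and is harmonic in $W'_j$. The first term involves a bounded number of the $s_i$. So Lemma~\ref{lem:entropy} provides a set $\cN_j$ of few functions such that every function~\eqref{eq:class} is within distance $2$ of $\cN_j$ on $\partial W_j$.

\subsection{The good event}

Let $\cG$ be the set of $X$ with the following five properties.
\begin{enumerate}
\item[(G1)] We have $U_x\ge h_1$ for all $x\in V$, and $F(M\I)\le M^2$.
\item[(G2)] For each $x\in V$, take the least solution of~\eqref{eq:relay} in $\{y\in V:\dist(x,y)<r\}$, with $k=\lfloor U\rfloor$ and a constant value prescribed on the rest of $V$. Its value at $x$ is the same whether this constant is $0$ or $M^2$.
\item[(G3)] For all $\bs\in\cS$, the functions $v=F(X)-F(\tau_{-\bs}X)$ and $v'=\inn(F(X))-\inn(F(\tau_{-\bs}X))$ satisfy
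\[
|v-G_Vf_\bs|\le N\ \text{ on }V,\qquad|v'-PG_Vf_\bs|\le N\ \text{ on }V\cap\Lambda .
\]
\item[(G4)] We have $u(X)\le2h$, and $D_{Q\cap V}(u(X))\le L^\eps r^b$ for all cubes $Q$ of side at most $27r$.
\item[(G5)] With the stacks $Y(X)$, for all $j\ge1$ and all $\beta\le h_1$ vanishing off $V$,
\[
D_{W_j}(u_{W_j}^\beta)\le2\dist(\beta,\cN_j)+L^\eps r^b .
\]
\end{enumerate}

\begin{lemma}\label{lem:good}
The event $\cG$ holds w.o.p.
\end{lemma}

\begin{proof}
Property (G1) fails with probability at most $L^C/M$, by Markov's inequality and $\E F(M\I)\le CL^2M$. Properties (G4) and (G5) follow from Lemmas~\ref{lem:predict}, \ref{lem:regular} and~\ref{lem:net}, together with~\eqref{eq:scales}.

If (G2) fails, then one of at most $L^CM^2$ additional walks travels distance $r-1$ without meeting $\Lambda$. From any starting point, the expected hitting time of $\Lambda$ is at most $C\ell^d\log L\le Cr^2K^{-1}\log L$, by the usual bound on the torus of side $\ell$. So a walk avoids $\Lambda$ for $r^2K^{-1/2}$ steps with probability at most $Ce^{-c\sqrt K/\log L}$. It travels distance $r-1$ within this time with probability at most $Ce^{-c\sqrt K}$. Both are much smaller than $M^{-3}$.

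For (G3), first fix $\bs$. The variable $X'=\tau_{-\bs}X$ has the law of $X$; denote its uniform variables by $U'$. Under (G1), no reduction modulo $M$ takes place. Then $v$ is the odometer, in the stacks $Y(X')$, of $\lfloor U'_y+\phi_\bs(y)\rfloor-\lfloor U'_y\rfloor$ particles started at each $y$, and $v'$ counts their arrivals.

These numbers of particles are independent. Each equals $\lfloor\phi_\bs(y)\rfloor$ plus a Bernoulli variable, and has mean $\phi_\bs(y)$. The particles follow independent walks. Their mean odometer solves $F=\phi_\bs+\I_{V\setminus\Lambda}PF$, so it equals $G_Vf_\bs$, and the mean number of arrivals is $PG_Vf_\bs$. The contribution $Z$ of a single particle to either count at a given site satisfies $\E Z^i\le i!\,(C\log L)^{i-1}\E Z$. By Bernstein's inequality and~\eqref{eq:range}, a deviation of $N/2$ has probability at most
\[
2\exp\big(-cN^2/(hK^d\log L)\big)\le2\exp\big(-cK^dL^{0.01b}/\log L\big).
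\]
This allows a union bound over a grid of mesh $L^{-C}$ in $\{\bs\ge0:\bg\cdot\bs\le3h\}$, where~\eqref{eq:range} still holds. The grid has at most $\exp(CK^d\log L)$ points. Both $v$ and $v'$ increase with $\bs$, so the bounds extend from the grid to $\cS$.
\end{proof}

\subsection{Comparison of two environments}

On $\cG$, define $T(X)=-u(X)(x_0)\in[-2h,0]$. Take $\bt=(2N,0,\dots,0)$, $a_0=0$, and $a_j=a=C_1L^\eps r^b$ for $j\ge1$, where $C_1$ is a large constant.

\begin{lemma}\label{lem:compare}
If $X\in\cG$, $X''=\tau_\bs X'\in\cG$ and $\bs-\bt$ covers $(X,X')$, then $T(X'')\le T(X)+\bg\cdot\bs$.
\end{lemma}

\begin{proof}
The claim is trivial if $\bg\cdot\bs>2h$, so assume $\bs\in\cS$. Write $Y,Y',Y''$ for the three families of stacks, $u''=u(X'')$, and $J=\{j:X_j\ne X'_j\}$. We will show that $u(X)\le\bar u$, where
\[
v=F(X'')-F(X')\ge0,\qquad\bar u=v+u''.
\]
This suffices. Indeed, (G3) for $X''$, the bounds~\eqref{eq:weights} and $s_0\ge N$ give $v(x_0)\le G_Vf_\bs(x_0)+N\le\bg\cdot\bs$.

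\textbf{Step 1: $\bar u$ is a supersolution for $Y'$.}
We have $Y''=\theta^vY'$. On $V\setminus\Lambda$, subtracting two instances of~\eqref{eq:relay} gives $v-\inn^{Y'}(v)\ge0$. On $V\cap\Lambda$, property (G3) for $X''$ gives
\[
v-\inn^{Y'}(v)\ge G_Vf_\bs-PG_Vf_\bs-2N\ge s_0-2N\ge0 .
\]
Adding the inequality $\inn^{Y'}(v)-v\le0$ to~\eqref{eq:super} for $u''$ and $Y''$, we obtain~\eqref{eq:super} for $\bar u$ and $Y'$.

\textbf{Step 2: $Y$ and $Y'$ agree away from $J$.}
By (G1) for $X$ and $X''$, both $F(X)$ and $F(X')$ are at most $M^2$. Let $x\in V$ be at distance more than $r$ from all $B_j$ with $j\in J$. Then $X$ and $X'$ have the same stacks and uniform variables within distance $r$ of $x$. So both $F(X)(x)$ and $F(X')(x)$ lie between the two values in (G2) for $X$, which are equal. Thus $Y$ and $Y'$ agree at $x$.

Consequently, $\bar u$ satisfies~\eqref{eq:super} for $Y$ at every site of $V$ at distance more than $r+1$ from these blocks.

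\textbf{Step 3: repairing $\bar u$ near $J$.}
For $j\in J$, let $w_j=u_{W_j}^{\bar u}$, computed with the stacks $Y$. By (G3) and (G4) for $X''$, we have $\bar u\le h_1$. Moreover, on $q_j$ the function $\bar u$ is within $N+L^\eps r^b$ of
\[
G_{W'_j}(\eta-\zeta+f_\bs)+H_{W'_j}(u''+G_Vf_\bs),
\]
which is of the form~\eqref{eq:class}. So (G5) for $X$ gives $D_{W_j}(w_j)\le CL^\eps r^b$.

Write $H=H_{W_j}$ and $G=G_{W_j}$. By (G4) and (G3) for $X''$, we have on $W_j$
\begin{align*}
Hu''+G(\eta-\zeta)&\le u''+L^\eps r^b,\\
Hv\le HG_Vf_\bs+N=G_Vf_\bs-Gf_\bs+N&\le v-aGf_j+2N .
\end{align*}
The last inequality uses $s_j\ge a$. Altogether,
\[
w_j\le\bar u-aGf_j+CL^\eps r^b\qquad\text{on }W_j .
\]

Let $x\in V$ be within distance $r+1$ of $B_j$. The number $Gf_j(x)$ equals $r^{-2}$ times the expected exit time from $W_j$, plus the probability of leaving $W_j$ by a jump into $V^c$. With probability at least $c$, the walk from $x$ stays in $Q_j$ for $r^2$ steps. In that case it either stays in $W_j$ for $r^2$ steps, or leaves $W_j$ by a jump into $V^c$. Hence $Gf_j(x)\ge c$, and $w_j(x)\le\bar u(x)$ if $C_1$ is large enough.

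By Steps~2 and~3, Lemma~\ref{lem:glue} applies with the stacks $Y$ and gives $u(X)\le\bar u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:conc}]
By~\eqref{eq:scales} and~\eqref{eq:weights}, we have $\bg\cdot\bt\le r^b$ and
\[
\Big(\sum_ja_j^2\gamma_j^2\Big)^{1/2}\prec L^\eps r^bK^{b_*}\le L^{b'+\eps}.
\]
Lemmas~\ref{lem:robust}, \ref{lem:good} and~\ref{lem:compare} show that $u(X)(x_0)$ is w.o.p.\ within $L^{b'+2\eps}$ of a constant. By the last part of Lemma~\ref{lem:predict}, it can be coupled with $\xi\sim\pi_V$ so as to equal $G_V(\eta-\xi)(x_0)+O_\prec(\sqrt h)$. So $G_V\xi(x_0)$ is w.o.p.\ within $2L^{b'+2\eps}$ of a constant. Since $0\le G_V\xi\le CL^2$, we may replace this constant by the mean, at the cost of another constant factor. As $\eps$ and $x_0$ were arbitrary, the proof is complete.
\end{proof}

\section{The mean of the stationary state}\label{sec:mean}

It remains to show that $\psi_V$ is close to a fixed multiple of $g_V$. The idea is that a domain holding more than density $t$ keeps the odometer bounded at density $t$, while a domain holding less makes it grow.

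\begin{proposition}\label{pro:mean}
For $b\in(b_*,2]$, the statement $\cH(b)$ implies $\cH(b')$.
\end{proposition}

\begin{proof}
Let $\zeta_0$ be the constant in $\cH(b)$. Fix $\eps\in(0,b-b')$ and put $A_L=L^{b'+\eps}$. Define
\[
\zeta_L^+=\max\frac{\psi_W(x)-A_L}{g_W(x)},\qquad\zeta_L^-=\min\frac{\psi_W(x)+A_L}{g_W(x)},
\]
where the extrema are over $x\in W\subseteq V_L$. Note that $\zeta_L^+\le1$ and $\zeta_L^-\ge0$. Let $\rho_L\in[0,1]$ be the value of $\psi_{V_L}/g_{V_L}$ at a central site. Then $|\rho_L-\zeta_0|\prec L^{b-2}$, and
\begin{equation}\label{eq:rho}
\zeta_L^+\ge\rho_L-CA_LL^{-2},\qquad\zeta_L^-\le\rho_L+CA_LL^{-2}.
\end{equation}

We claim that, for large $L$,
\begin{equation}\label{eq:order}
\zeta_{L_1}^+<\zeta_{L_2}^-\qquad\text{for all }L_1,L_2\in\{L,2L\}.
\end{equation}
Otherwise, let $t$ be the point of $[\zeta_{L_2}^-,\zeta_{L_1}^+]\subseteq[0,1]$ closest to $\zeta_0$. By~\eqref{eq:rho}, we have $|t-\zeta_0|\prec L^{b-2}$. Hence $\|tg_W-\psi_W\|\prec L^b$ for all $W\subseteq V_{2L}$. By the choice of $t$, there are $x_i\in W_i\subseteq V_{2L}$ with
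\[
(tg_{W_1}-\psi_{W_1})(x_1)\le-A_L,\qquad(tg_{W_2}-\psi_{W_2})(x_2)\ge A_L .
\]

Let $\eta$ be i.i.d.\ Bernoulli with mean $t$. Let $h=\lceil L^{1.01b}\rceil$, so that $\sqrt h\le L^{b'}$, and let $V=V_{L^4}$. For $x\in V$, let $W_i^x$ be the translate of $W_i$ that carries $x_i$ to $x$.

By Proposition~\ref{pro:conc}, we may apply Lemma~\ref{lem:predict} to $W=W_i^x$ with $\psi=\psi_W$ and $R=L^{b'}$. For constant data $k\le h$, the prediction is $k+tg_W-\psi_W+O_\prec(L^{b_*})$, and it is positive when $k=h$. So w.o.p., for all $x\in V$ and $0\le k\le h$,
\[
u_{W_1^x}^h(x)\le h\qquad\text{and}\qquad u_{W_2^x}^k(x)\ge k+1 .
\]

The first inequality and Lemma~\ref{lem:glue} give $u_V\le h$. The second shows that if $u_V\ge k$ on a cube contained in $V$, then $u_V\ge k+1$ at all sites at distance more than $2L$ from the complement of that cube. Since $hL=o(L^4)$, we can repeat this $h+1$ times and find a site where $u_V>h$. This contradiction proves~\eqref{eq:order}.

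By~\eqref{eq:rho} and~\eqref{eq:order}, the numbers $\zeta_L^\pm$ and $\rho_{2L}$ are all within $CA_LL^{-2}$ of $\rho_L$. As $b'+\eps<2$, the sequence $\rho_L$ converges along powers of two to a limit $\zeta\in[0,1]$, which does not depend on $\eps$. Along this sequence, $|\zeta_L^\pm-\zeta|\le CA_LL^{-2}$. Since $g_W\le CL^2$, the definition of $\zeta_L^\pm$ now gives
\[
\|\psi_W-\zeta g_W\|\le CL^{b'+\eps}\qquad\text{for all }W\subseteq V_L .
\]
This extends to all $L$ by passing to the next power of two. Together with Proposition~\ref{pro:conc}, it proves $\cH(b')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:H}]
Start from $\cH(2)$ and iterate Proposition~\ref{pro:mean}. The exponents decrease to the largest fixed point of $b\mapsto b'$, which is $b_*$. After the first step the constant $\zeta$ is always $\lim_k\rho_{2^k}$. Since the relation $\prec$ tolerates a factor $L^\eps$, this gives $\cH(b_*)$.
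\end{proof}

\section{Comments on extensions of the results}\label{sec:comments}

The upper bounds in Theorems~\ref{thm:main} and~\ref{thm:window} rely on the initial condition through~\eqref{eq:iid}, and hold equally for Bernoulli initial conditions. The lower bounds in dimensions two and three use the Poisson law, in Steps~2 and~3 of their proof. We have not treated biased walks or dimension one.

Our estimates are precise only up to factors $L^{o(1)}$. In particular, for $d\ge4$ they do not decide whether $m(\mu)$ stays bounded as $\mu\uparrow\mu_c$.

Levine and Silvestri~\cite{LS} conjecture that the stationary state is hyperuniform, that is, that its fluctuations are smaller than $L^{d/2}$ by a power of $L$. For smooth statistics in dimensions two and three, Theorem~\ref{thm:stat} reaches the exponent $d/2$ but does not go below it, and we do not prove this conjecture. If it holds, one expects initial conditions more regular than i.i.d.\ ones to have a smaller exponent than that of Theorem~\ref{thm:main}.

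\begin{thebibliography}{99}\small

\bibitem{Al} K. S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997).

\bibitem{AS} S. N. Armstrong and C. K. Smart. Quantitative stochastic homogenization of elliptic equations in nondivergence form. \emph{Arch. Ration. Mech. Anal.} 214 (2014).

\bibitem{AFG} A. Asselah, N. Forien and A. Gaudilli\`ere. The critical density for activated random walks is always less than 1. \emph{Ann. Probab.} 52 (2024).

\bibitem{BS} D. P. Bertsekas and S. E. Shreve. \emph{Stochastic Optimal Control: The Discrete-Time Case}. Academic Press, 1978.

\bibitem{BP1} A. Bou-Rabee and C. Panagiotis. Sharpness and critical scaling of parking. arXiv:2609.02820.

\bibitem{BP2} A. Bou-Rabee and C. Panagiotis. Quantitative explosion and percolation of the divisible sandpile. arXiv:2609.02829.

\bibitem{CCFS} J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer. Finite-size scaling and correlation lengths for disordered systems. \emph{Phys. Rev. Lett.} 57 (1986).

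\bibitem{DRS} R. Dickman, L. T. Rolla and V. Sidoravicius. Activated random walkers: facts, conjectures and challenges. \emph{J. Stat. Phys.} 138 (2010).

\bibitem{F} N. Forien. A new proof of superadditivity and of the density conjecture for Activated Random Walks on the line. arXiv:2502.02579.

\bibitem{HJJ} C. Hoffman, T. Johnson and M. Junge. The density conjecture for activated random walk. arXiv:2406.01731.

\bibitem{JJM} T. Johnson, M. Junge and J. Meisel. Stationary activated random walk: regularity, heavy tails, and remixing. arXiv:2609.31843.

\bibitem{JR} T. Johnson and J. Richey. The odometer in subcritical activated random walk. \emph{Electron. Commun. Probab.} 31 (2026), no.~74.

\bibitem{LaL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{LL} L. Levine and F. Liang. Exact sampling and fast mixing of activated random walk. \emph{Electron. J. Probab.} 29 (2024).

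\bibitem{LS} L. Levine and V. Silvestri. Universality conjectures for activated random walk. \emph{Probab. Surv.} 21 (2024).

\bibitem{McD} C. McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, Cambridge University Press, 1989.

\bibitem{NF} O. Narayan and D. S. Fisher. Threshold critical dynamics of driven interfaces in random media. \emph{Phys. Rev. B} 48 (1993).

\bibitem{R} L. T. Rolla. Activated random walks on $\Z^d$. \emph{Probab. Surv.} 17 (2020).

\bibitem{RS} L. T. Rolla and V. Sidoravicius. Absorbing-state phase transition for driven-dissipative stochastic dynamics on $\Z$. \emph{Invent. Math.} 188 (2012).

\bibitem{RSZ} L. T. Rolla, V. Sidoravicius and O. Zindy. Universality and sharpness in activated random walks. \emph{Ann. Henri Poincar\'e} 20 (2019).

\bibitem{RT} L. T. Rolla and L. Tournier. Non-fixation for biased activated random walks. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54 (2018), 938--951.

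\bibitem{SiT} V. Sidoravicius and A. Teixeira. Absorbing-state transition for stochastic sandpiles and activated random walks. \emph{Electron. J. Probab.} 22 (2017).

\bibitem{StT} A. Stauffer and L. Taggi. Critical density of activated random walks on transitive graphs. \emph{Ann. Probab.} 46 (2018).

\end{thebibliography}

\end{document}
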